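\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
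\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the Optimal Lower Tail of the Smallest Singular Value of Log-Concave Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $N\times n$ matrix, $N\ge n$, distributed according to an arbitrary isotropic log-concave measure on $\R^{Nn}$, and let $d=N-n+1$. We prove that, for every $\eps>0$, the smallest singular value of $A$ is below $\eps d/(\sqrt N\log(2N/d))$ with probability at most $(C\eps)^d$. No independence or symmetry is assumed, and there is no additive error term. Up to the value of the absolute constant $C$, the estimate is optimal for all $N$, $n$ and $\eps\le1$.
\end{abstract}

\section{Introduction}

Let $N\ge n$, and let $\sigma_1(A)\ge\dots\ge\sigma_n(A)$ be the singular values of an $N\times n$ random matrix $A$. The last of them,
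$$\sigma_n(A)=\min_{x\in\bS^{n-1}}|Ax|,$$
measures how far $A$ is from losing rank, and it is usually the hard part of the condition number $\sigma_1(A)/\sigma_n(A)$. Write $d=N-n+1$. For independent, identically distributed, centered sub-Gaussian entries of variance one, Rudelson and Vershynin \cite{RV1,RV2} proved that
\begin{equation}\label{eq:RV}
\bp\big(\sigma_n(A)\le\eps d/\sqrt N\big)\le(C\eps)^d+e^{-cN}.
\end{equation}

We ask what remains of \eqref{eq:RV} when convexity is the only structure available. Call $A$ \emph{isotropic log-concave} if, as a vector in $\R^{Nn}$, it has a log-concave density, mean zero and identity covariance. Square matrices with independent log-concave columns were treated by Adamczak, Gu\'edon, Litvak, Pajor, Tomczak-Jaegermann \cite{AGLPT} and by Tikhomirov \cite{T}. Adamczak and Chafa\"i \cite{AC} obtained a polynomial bound for unconditional laws. The closest earlier work is that of Fernandez, Livshyts and Mui \cite{FLM}. They proved \eqref{eq:RV} for isotropic log-concave matrices which either have independent columns, or are square and unconditional. Without these hypotheses, they showed that $\sigma_n(A)\ge c(\lambda)\sqrt N$ with exponentially high probability when $N\ge(1+\lambda)n$. They left the general case as an open problem, and expressed doubt that the answer would be the same.

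We solve this problem. The correct scale differs from the one in \eqref{eq:RV} by a logarithm:
$$s=s_{N,n}:=\frac{d}{\sqrt N\,\log(2N/d)}.$$
Our main result is the lower tail estimate at this scale, for every aspect ratio:

\begin{thm}\label{thm:main}
Let $A\in\R^{N\times n}$, $N\ge n$, be an isotropic log-concave matrix. Then for every $\eps>0$,
\begin{equation}\label{eq:main}
\bp\big(\sigma_n(A)\le\eps\, s_{N,n}\big)\le(C\eps)^{N-n+1},
\end{equation}
where $C>0$ is an absolute constant.
\end{thm}

Our second result shows that neither the scale nor the probability can be improved:

\begin{thm}\label{thm:sharp}
Let $N\ge n$, and let $W\in\R^{N\times n}$ have density proportional to $\exp(-\sum_j\sigma_j(W))$. A scalar multiple $A$ of $W$ is isotropic and log-concave, and for every $\eps\in(0,1]$,
$$\bp\big(\sigma_n(A)\le\eps\, s_{N,n}\big)\ge(c\eps)^{N-n+1},$$
where $c>0$ is an absolute constant.
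\end{thm}

On the way to Theorem \ref{thm:main} we bound the number of small singular values at every scale. We use the smoothed count
$$\cN_A(\eta):=\sum_{j=1}^n\frac{\eta^2}{\sigma_j(A)^2+\eta^2}.$$

\begin{thm}\label{thm:count}
Let $A\in\R^{N\times n}$, $N\ge n$, be an isotropic log-concave matrix. Then for all $\lambda\ge1$ and $\eta>0$,
$$\log\E e^{\lambda\cN_A(\eta)}\le C_\lambda\Big(1+\eta\sqrt N\log\big(2+\sqrt N/\eta\big)\Big),$$
where $C_\lambda$ depends only on $\lambda$. In particular, $\log\E e^{\lambda\cN_A(s)}\le C'_\lambda d$.
\end{thm}

For square matrices, Theorem \ref{thm:main} reads
$$\bp\Big(\sigma_n(A)\le\frac{\eps}{\sqrt n\,\log(2n)}\Big)\le C\eps,$$
and together with Lemma \ref{lem:norm} it shows that the condition number is typically $O(n\log n)$. For tall matrices it gives the whole lower tail, and the optimal order $c(\lambda)\asymp\lambda/\log(2/\lambda)$ for $\lambda\le1$. By Theorem \ref{thm:sharp}, the estimate \eqref{eq:RV} is false in general. The two logarithm-free results of \cite{FLM} therefore need some additional hypothesis, and they are not special cases of \eqref{eq:main}.

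Let us describe the argument. The obstacle pointed out in \cite{FLM} is that a column of $A$, conditioned on the other columns, need not be close to isotropic. We condition instead on the pair $(Av,A^\top u)$, where $u,v$ are approximate singular vectors, and we change this pair while the rest of the matrix follows by optimal transport. We decompose the law of $A$ into strongly log-concave pieces for which, outside a negligible set of $(u,v)$, a change of size $b$ costs only $Cb\sqrt N$ in entropy and moves the matrix by a controlled amount. This step uses the recent resolution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL,SZ,BK} and the slicing theorem \cite{KL,B}. Infinitesimal moves bound the real part of the Stieltjes transform of the singular values. The imaginary part is then larger by at most a logarithm, which is Theorem \ref{thm:count}. Finite moves give the exponent $d$, once we control the other singular values that may follow the one being moved.

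The pieces of the decomposition are those of Eldan's stochastic localization \cite{El,LV}, in the Bayesian form used in \cite{KP}. The transport estimates rest on McCann's displacement convexity \cite{Mc}, used as in the HWI inequality of Otto and Villani \cite{OV}. The soft edge in Lemma \ref{lem:norm} is modeled on the barrier of Batson, Spielman and Srivastava \cite{BSS}. Theorem \ref{thm:sharp} is suggested by the known logarithmic singularity of the eigenvalue density for the Freud weight $e^{-|x|}$, see \cite{CKM}.

Section 2 collects the tools, and Section 3 settles the tall case. Sections 4 and 5 contain the decomposition and the transport estimates. Theorem \ref{thm:count} is proved in Section 6, Theorem \ref{thm:main} is completed in Sections 7 and 8, and Theorem \ref{thm:sharp} is proved in Section 9.

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix. Distances, neighborhoods and Lipschitz constants refer to this norm. The operator norm is $\|\cdot\|$. The letters $c,C$ denote positive constants which may change from line to line, and which are absolute unless stated otherwise. The law of $A$ is $\mu$, and $\sigma_{(j)}=\sigma_{n+1-j}$ is the $j$-th smallest singular value.

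We use three results on log-concave measures.

\begin{thm}[Klartag, Lehec \cite{KL}; see also \cite{B}]\label{thm:slicing}
A log-concave density on $\R^m$ with covariance $\Sigma$ is bounded by $C^m(\det\Sigma)^{-1/2}$.
\end{thm}

\begin{thm}[Paouris \cite{P}]\label{thm:paouris}
An isotropic log-concave vector $X\in\R^m$ satisfies $\bp(|X|\ge Cr\sqrt m)\le e^{-r\sqrt m}$ for all $r\ge1$.
\end{thm}

\begin{thm}[the KLS theorem, {\cite[Theorem 1.1]{BKL}}; see also \cite{SZ,BK}]\label{thm:kls}
A log-concave vector $X$ satisfies the Poincar\'e inequality $\Var\varphi(X)\le C\|\Cov X\|\,\E|\nabla\varphi(X)|^2$ for all locally Lipschitz, square integrable $\varphi$.
\end{thm}

By \cite{GM}, Theorem \ref{thm:kls} implies that
\begin{equation}\label{eq:conc}
\bp(\dist(A,\cG)\ge r)\le Ce^{-cr}\qquad\text{whenever }\mu(\cG)\ge1/3.
\end{equation}
A density $f$ is \emph{$t$-strongly log-concave} if $f(x)e^{t|x|^2/2}$ is log-concave. Its covariance is then at most $I/t$, by the Brascamp--Lieb inequality $\Var\varphi\le\E\langle(-\nabla^2\log f)^{-1}\nabla\varphi,\nabla\varphi\rangle$ \cite{BL}. For a log-concave probability density $g$ on $\R^m$, integrating $\sqrt{g(x)g(x_0)}\le g((x+x_0)/2)$ gives
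\begin{equation}\label{eq:sqrt}
\int\sqrt g\le2^m(\sup g)^{-1/2}.
\end{equation}
The next statement is the Monge--Amp\`ere equation along a displacement interpolation, combined with the concavity of $\log\det$.

\begin{thm}[McCann \cite{Mc}]\label{thm:mccann}
Let $g_0,g_1$ be compactly supported probability densities on $\R^m$, and let $(X_0,X_1)$ be their optimal coupling for the quadratic cost. For $\alpha\in(0,1)$, the vector $X_\alpha=(1-\alpha)X_0+\alpha X_1$ has a density $g_\alpha$, and $g_\alpha(X_\alpha)\le g_0(X_0)^{1-\alpha}g_1(X_1)^\alpha$ almost surely.
\end{thm}

\paragraph{Singular values.} The vector of singular values is a $1$-Lipschitz function of the matrix. Hence, for any matrices $A,A'$ of the same size,
\begin{equation}\label{eq:lip}
\Big|\sqrt{\cN_A(b)}-\sqrt{\cN_{A'}(b)}\Big|\le\frac{|A-A'|}b,\qquad
\log\frac{\det(A^\top A+b^2)}{\det(A'^\top A'+b^2)}\le\frac{2|A-A'|}{b}\sqrt{\cN_{A'}(b)}.
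\end{equation}
For the second bound, apply $\log x\le x-1$ to each ratio $(\sigma_j^2+b^2)^{1/2}/(\sigma_j'^2+b^2)^{1/2}$ and use Cauchy--Schwarz. If $A'$ is obtained from $A$ by deleting $j$ columns, interlacing gives
\begin{equation}\label{eq:inter}
\sigma_{(1)}(A')\le\sigma_{(j+1)}(A),\qquad \cN_A-j\le\cN_{A'}\le\cN_A.
\end{equation}
Deleting columns preserves isotropy and log-concavity.

\paragraph{Fibers.} Let $U\in\R^{N\times k}$ and $V\in\R^{n\times k}$ have orthonormal columns. We give the pairs $(U,V)$ the uniform probability measure, and write $(u,v)$ when $k=1$. Put
$$T=T_{U,V}:=\{\theta\in\R^{N\times n}:(I-UU^\top)\theta(I-VV^\top)=0\}.$$
This space has dimension $k(N+n-k)$, and its elements have rank at most $2k$. We regard $B\in T^\perp$ as an $(N-k)\times(n-k)$ matrix. For $p\in T$, the integral over the fiber $p+T^\perp$ is denoted by
$$\int_p\Phi:=\int_{T^\perp}\Phi(p+B)\,dB,$$
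and $f_T(p)=\int_pf$ is the marginal of a density $f$.

The Jacobian of the singular value decomposition is $\prod_j\sigma_j^{d-1}\prod_{i<j}|\sigma_i^2-\sigma_j^2|$, see \cite{ER}. Applying this to both $A$ and $B$ gives, for $\Phi\ge0$,
\begin{equation}\label{eq:svd}
\int\sum_a\Phi(a,A)\,dA=c_k\,\E_{U,V}\int_{0<a_1<\dots<a_k}\varpi(a)\bigg[\int_{p(a)}\Phi(a,\cdot)\prod_{i=1}^k|\det(B^\top B-a_i^2)|\bigg]da .
\end{equation}
Here the sum runs over increasing $k$-tuples of singular values of $A$, and
$$p(a)=U\,{\rm diag}(a)V^\top,\quad\varpi(a)=\prod_ia_i^{d-1}\prod_{i<j}(a_j^2-a_i^2),\quad c_k=2^{-k}\prod_{i=1}^k|\bS^{N-i}||\bS^{n-i}|.$$
Recall that $|\bS^{m-1}|\le(C/m)^{m/2}$.

\paragraph{Approximate singular vectors.} Let $H=H_A=\left(\begin{smallmatrix}0&A\\A^\top&0\end{smallmatrix}\right)$ and $\zeta=E+i\eta$ with $\eta>0$. The centered Gaussian vector $w=(\xi,\omega)\in\R^N\times\R^n$ with covariance $((H-E)^2+\eta^2)^{-1}$ has density
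\begin{equation}\label{eq:kernel}
(2\pi)^{-\frac{N+n}2}|\zeta|^{d-1}\prod_j|\sigma_j^2-\zeta^2|\;e^{-S_E-\eta^2|w|^2/2},\qquad S_E:=\tfrac12|(H-E)w|^2 .
\end{equation}
To $w$ we always attach $u=\xi/|\xi|$, $v=\omega/|\omega|$ and $T=T_{u,v}$. Then $S_E=S_E(p,w)$ depends on $A$ only through its orthogonal projection $p=P_TA$. Write $p=a\,uv^\top+yv^\top+uz^\top$ with $y\perp u$ and $z\perp v$. The function $2S_E$ is nonnegative and quadratic in $p$, with leading part $|w|^2a^2+|\omega|^2|y|^2+|\xi|^2|z|^2$. Therefore
\begin{equation}\label{eq:mass}
\int_Te^{-S_E}\,dp\le(2\pi)^{\frac{N+n-1}2}|\omega|^{1-N}|\xi|^{1-n}|w|^{-1}.
\end{equation}

\section{Lower tail estimates in the tall case}

We begin with an estimate which has the right exponent but loses a factor $C^N$.

\begin{prop}\label{prop:tall}
Let $A\in\R^{N\times n}$ be isotropic and log-concave. For $\eps\in(0,1]$ and $r\ge0$,
$$\bp\big(\sigma_n(A)\le\eps\sqrt N,\ |A|\ge r\sqrt{Nn}\big)\le C^N(1+r)^{-2n}\eps^d .$$
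\end{prop}

\begin{proof}
Let $f$ be the density of $A$, and put $h(x)=(1+|x|/\sqrt{Nn})^{2n}$. Theorem \ref{thm:paouris} gives $\E h(A)\le C^n$. We claim that $\int_ph^2f\le C^N$ for all $u,v$ and all $p\in T_{u,v}$.

Put $\phi(p')=\int_{p'}f\one_{\{|x|\le2\sqrt{Nn}\}}$. Then $\int\phi\ge3/4$, and $\phi\le C^N$ by Theorem \ref{thm:slicing}, so $\int\sqrt\phi\ge C^{-N}$. If $|x'|\le2\sqrt{Nn}$, then $h(x)\le9^nh((x+x')/2)$. The Pr\'ekopa--Leindler inequality on the fibers therefore gives
$$\Big(\phi(p')\int_ph^2f\Big)^{1/2}\le9^n\int_{(p+p')/2}hf .$$
Integrating in $p'$ proves the claim.

For $a\le\sqrt N$, the AM--GM inequality gives $|\det(B^\top B-a^2)|\le(2N)^{n-1}h(A)$. By \eqref{eq:svd} with $k=1$, the probability in question is at most
$$C^NN^{-N/2}n^{-n/2}(\eps\sqrt N)^dN^{n-1}(1+r)^{-2n}\le C^N(N/n)^{n/2}(1+r)^{-2n}\eps^d .$$
Finally, $(N/n)^n\le e^N$.
\end{proof}

Taking $r=0$ proves Theorem \ref{thm:main} when $d\ge N/2$, and also when $N$ is bounded. In Sections 4--8 we therefore assume that $d\le N/2$, and that $N$ is large in terms of all fixed parameters. Then $n\ge N/2$ and $s\le d/\sqrt N$. We fix an absolute constant $R\ge1$ such that the ball $\cK=\{|A|\le RN\}$ satisfies
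\begin{equation}\label{eq:ball}
\bp(A\notin\cK)\le e^{-N},\qquad\bp(\sigma_n(A)\le\eps\sqrt N,\ A\notin\cK)\le e^{-N}\eps^d\quad(0<\eps\le1).
\end{equation}

\section{Decomposition into regular measures}

Fix an integer $k\ge1$ and a number $K\ge1$. In the following definition $C_1$ is an absolute constant, while $\kappa\in(0,1)$ depends on $k$ and $K$. Both are supplied by Proposition \ref{prop:decomp}. It is important that $C_1$ does not depend on $K$.

\begin{definition}
A probability measure $\nu$ on $\cK$ with density $f$ is \emph{$t$-regular} if $f$ is $t$-strongly log-concave and the following hold.
\begin{itemize}
\item[(R1)] $\sup f_T\le e^{C_1kN}$ for every $(U,V)$.
\item[(R2)] There is a set $\Omega$ of pairs $(U,V)$, of measure at most $e^{-KN}$, outside of which $f_T(p)\ge e^{-C_1kN}\sup f_T$ for all $p\in T$ with $|p|\le4\kappa\sqrt N$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:decomp}
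There are $\kappa,t_0\in(0,1)$, depending only on $k$ and $K$, with the following property. For every $t\in(0,t_0]$ there are a set $\cG_t\subset\cK$ with $\mu(\cG_t)\ge1/3$, and a measure $\pi$ on the family of $t$-regular measures, such that
$$\tfrac12\,\mu|_{\cD_t}\le\int\nu\,d\pi(\nu)\le\mu,\qquad\text{where }\cD_t:=\big\{A\in\cK:\dist(A,\cG_t)\le\sqrt{N/t}\big\}.$$
\end{prop}

Let $\mu'$ be $\mu$ conditioned on $\cK$. Unit linear functionals have bounded fourth moments under $\mu$. By \eqref{eq:ball}, the barycenter of $\mu'$ thus has norm at most $1$, and $I/2\preceq\Cov\mu'\preceq2I$. Define probability measures
$$d\mu_{t,\vt}(x)\propto e^{\langle\vt,x\rangle-t|x|^2/2}\,d\mu'(x),\qquad\vt\in\R^{N\times n},$$
and let $a_t(\vt)$ be the barycenter of $\mu_{t,\vt}$, so that $\nabla a_t=\Cov\mu_{t,\vt}\preceq I/t$. Let $X\sim\mu'$, let $G$ be an independent standard Gaussian matrix, and put $\vt_t=tX+\sqrt t\,G$. The conditional law of $X$ given $\vt_t$ is $\mu_{t,\vt_t}$. We will show that this law typically has a small barycenter, and a covariance which is bounded below on most of the spaces $T$.

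\subsection{The barycenter}

\begin{lem}\label{lem:norm}
Let $Y$ be a random vector with a density whose Poincar\'e constant is at most $C$, and let $G$ be independent of $Y$. Let $H=H(Y)$ and $Z=Z(Y,G)$ be centered symmetric $M\times M$ matrices such that $\E[H\,|\,Z]=Z$ and $Z$ is $1$-Lipschitz in $Y$. Put $\varrho=1+\E\|\sum_i(\partial_iZ)^2\|$, with derivatives taken in $Y$. Then for all $\alpha,\Delta>0$,
$$\E\|Z\|\le2\Delta+\frac{2\E|Z|}{\alpha\Delta}+C\Big(\alpha^2+\frac\varrho{\Delta^2}+\frac{M\varrho}{\alpha^2\Delta^4}\Big)^{1/2}\big(\E\|H\|^2\big)^{1/2}.$$
In particular, every centered $1$-Lipschitz symmetric $H(Y)$ satisfies $\E\|H\|^2\le CM$.
\end{lem}

\begin{proof}
Let $\ell=\max(0,\lambda_{\max}(Z))$. For $z>\ell$ put $\mathsf R=(z-Z)^{-1}$, $\Phi=\mathsf R-1/z$ and $\mathsf S=\mathsf R+1/z$. Then $\partial_z\Phi=-\mathsf S\Phi$, so $|\Phi|$ decreases in $z$. From now on, $z$ is the least number with $z\ge\Delta$, $z>\ell$ and $|\Phi|\le\alpha$. It is a locally Lipschitz function of $Z$, and $|\Phi|=\alpha$ if $z>\Delta$. Since $(z-Z)\Phi=Z/z$,
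\begin{equation}\label{eq:edge}
\tr(Z\Phi^2)=z|\Phi|^2-\tr(Z\Phi)/z\ge\alpha^2(\ell-\Delta)-\alpha|Z|/\Delta .
\end{equation}

We have $\partial_i\Phi=\mathsf R(\partial_iZ)\mathsf R-(\partial_iz)\mathsf S\Phi$. Almost everywhere, either $\nabla z=0$ or $\partial_iz=\tr(\mathsf R^2\Phi\,\partial_iZ)/\tr(\mathsf S\Phi^2)$. As $0\prec\mathsf R\preceq\mathsf S$ and these matrices commute with $\Phi$,
$$\sum_i|(\partial_iz)\mathsf S\Phi|^2\le\frac{|\mathsf R^2\Phi|^2\,|\mathsf S\Phi|^2}{(\tr\mathsf S\Phi^2)^2}\le\|\mathsf S\|^4\le(\alpha+2/\Delta)^4 .$$
In the other term we expand $\mathsf R=\Phi+1/z$ and use $\sum_i|\Phi(\partial_iZ)\Phi|^2\le|\Phi|^4$. With $\bar\Phi=\E[\Phi\,|\,G]$, the Poincar\'e inequality yields
$$\E|\Phi-\bar\Phi|^2\le C\big(\alpha^4+\alpha^2\varrho/\Delta^2+M\varrho/\Delta^4\big).$$
Since $H$ is centered and independent of $\bar\Phi$,
$$\E\tr(Z\Phi^2)=\E\tr\big(H(\Phi^2-\bar\Phi^2)\big)\le2\alpha\big(\E\|H\|^2\big)^{1/2}\big(\E|\Phi-\bar\Phi|^2\big)^{1/2}.$$
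Together with \eqref{eq:edge} this bounds $\E\ell$. Adding the same bound for $-Z$ proves the first claim.

If $Z=H$, then $\varrho\le2M$, $\E|H|\le CM$ and $(\E\|H\|^2)^{1/2}\le\E\|H\|+C$. With $\Delta=\sqrt M/\alpha$ and $\alpha\le1$ we get $\E\|H\|\le C\sqrt M/\alpha+C\alpha\,\E\|H\|$. It remains to take $\alpha$ small.
\end{proof}

\begin{lem}\label{lem:bary}
For $t\le1$ we have $\E\|a_t(\vt_t)\|\le C\max(t,1/N)^{1/16}\sqrt N$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:norm} with $Y=X$, $H=H_{X-\E X}/\sqrt2$ and $Z=\E[H\,|\,\vt_t]$. Its last assertion gives $\E\|X\|^2\le CN$. The derivative of $a_t(\vt_t)$ in $X$ is $J=t\Cov\mu_{t,\vt_t}$, and $J^2\preceq J\preceq I$. For a unit vector $y\in\R^N$,
$$\sum_j|J(ye_j^\top)|^2\le t\,\E\big[|X^\top y|^2\,\big|\,\vt_t\big]\le t\,\E\big[\|X\|^2\,\big|\,\vt_t\big],$$
and the same holds with rows and columns exchanged. Hence $\varrho\le1+CtN$. For a unit matrix $e$, the variable $g=\langle a_t(\vt_t)-\E X,e\rangle$ satisfies
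$$\E g^2=\E\big[(g-\E[g\,|\,G])\langle X-\E X,e\rangle\big]\le C(\E|Je|^2)^{1/2}\le C\sqrt t ,$$
so $\E|Z|\le Ct^{1/4}N$. Now take $\alpha=\max(t,1/N)^{1/16}$ and $\Delta=\alpha\sqrt N$.
\end{proof}

\subsection{The covariance}

A symmetric operator $L$ on $\R^{N\times n}$ has two partial traces. They are the symmetric matrices with quadratic forms
$$y\mapsto\sum_j\langle L(ye_j^\top),ye_j^\top\rangle\quad\text{and}\quad z\mapsto\sum_i\langle L(e_iz^\top),e_iz^\top\rangle .$$
Both have Hilbert--Schmidt norm at most $\sqrt N|L|$. Let $[L]$ be the larger of their operator norms. Put $\Sigma(\vt)=\Cov\mu_{2,\vt}\preceq I$ and $Q(\vt)=[-\log\Sigma(\vt)]$.

\begin{lem}\label{lem:Q}
The function $Q$ is $C\sqrt N$-Lipschitz, and $\E Q(\vt_2)\le CN$.
\end{lem}

\begin{proof}
Let $W=\Sigma^{-1/2}(x-a_2(\vt))$ with $x\sim\mu_{2,\vt}$, and let $\mathcal T(e)=\E\langle W,e\rangle W\otimes W$. Theorem \ref{thm:kls}, applied to quadratic forms, gives $|\mathcal T(e)|\le C|e|$. We have $\partial_h\Sigma=\Sigma^{1/2}\mathcal T(\Sigma^{1/2}h)\Sigma^{1/2}$. So $L=-\log\Sigma$ satisfies
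$$\partial_hL=-\mathcal M\big(\mathcal T(\Sigma^{1/2}h)\big),\qquad\mathcal M(Y):=\int_0^\infty\frac{\Sigma^{1/2}}{\Sigma+r}\,Y\,\frac{\Sigma^{1/2}}{\Sigma+r}\,dr .$$
The map $\mathcal M$ is positive, unital and trace preserving, and $\mathcal M(Y)^2\preceq\mathcal M(Y^2)$ by Kadison's inequality. By the symmetry of third moments, $\sum_i|\mathcal T(\Sigma^{1/2}e_i)e|^2=|\mathcal T(e)\Sigma^{1/2}|^2\le C|e|^2$. It follows that
\begin{equation}\label{eq:dL}
|\partial_hL|\le C|h|,\qquad\sum_i(\partial_iL)^2\preceq CI .
\end{equation}
Thus the partial traces of $L$ are $C\sqrt N$-Lipschitz. The vector $\vt_2$ has a bounded Poincar\'e constant. By Lemma \ref{lem:norm}, it only remains to show that $\E L(\vt_2)\preceq CI$.

Let $e$ be a unit eigenvector of $\E L$ with eigenvalue $\ell>0$. The Poincar\'e inequality gives
$$\tfrac12\le\Var\langle X,e\rangle=\E\langle\Sigma e,e\rangle+\Var\langle a_2(\vt_2),e\rangle\le C\,\E\langle\Sigma e,e\rangle ,$$
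and, by \eqref{eq:dL}, also $\E|(L-\ell)e|^2\le C$. Since $e^{-x}\le e^{-\ell/2}+4(x-\ell)^2/\ell^2$ for $x\ge0$, we get $c\le e^{-\ell/2}+C/\ell^2$. Hence $\ell\le C$.
\end{proof}

\begin{lem}\label{lem:sub}
For all $k,K,K'$ there is $\delta\in(0,1)$ with the following property. If $0\prec\Sigma\preceq I$ and $[-\log\Sigma]\le K'N$, then for all $(U,V)$ outside a set of measure $e^{-KN}$ we have $\langle\Sigma\theta,\theta\rangle\ge\delta|\theta|^2$ for every $\theta\in T_{U,V}$.
\end{lem}

\begin{proof}
Let $\Pi$ be the spectral projection of $\Sigma$ for the interval $(0,\sqrt\delta]$. Then $[\Pi]\le\eps N$, where $\eps=2K'/\log(1/\delta)$ is small. For a standard Gaussian $g\in\R^n$, let $\Pi_g$ be the matrix of the form $y\mapsto|\Pi(yg^\top)|^2$. Its entries are quadratic forms in $g$, so
$$\|\E\Pi_g\|\le\eps N,\qquad\E|\Pi_g-\E\Pi_g|^2\le2|\Pi|^2=2\tr\Pi\le2\eps N^2 .$$
Thus $\E\|\Pi_g\|\le3\sqrt\eps N$.

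Let $\Theta$ be the set of unit matrices $\theta$ with $\langle\Sigma\theta,\theta\rangle\le\delta$. They satisfy $|\theta-\Pi\theta|\le\delta^{1/4}$, and so $y^\top\theta g\le\|\Pi_g\|^{1/2}+\delta^{1/4}|g|$ whenever $|y|\le1$. The set $\mathcal S=\{\theta^\top y:\theta\in\Theta,|y|\le1\}$ therefore has Gaussian width at most $C(\eps^{1/4}+\delta^{1/4})\sqrt N$. By Sudakov's inequality it is covered by $e^N$ balls of radius $\gamma=C(\eps^{1/4}+\delta^{1/4})$. The same holds for $\mathcal S'=\{\theta z:\theta\in\Theta,|z|\le1\}$.

Suppose that $\theta\in\Theta\cap T_{U,V}$. If $\|(I-UU^\top)\theta\|\ge\sqrt\gamma$, then $\mathcal S$ contains a vector of length at least $\sqrt\gamma$ in the range of $V$. Otherwise, since $\|\theta\|\ge1/\sqrt{2k}$, the set $\mathcal S'$ contains a vector of length at least $1/\sqrt{2k}$ within distance $\sqrt\gamma$ of the range of $U$. In both cases the center of one of our balls makes an angle at most $C\sqrt{k\gamma}$ with the range of $V$ or of $U$. This has probability at most $2e^N(C\sqrt{k\gamma})^{n/2}$, which is less than $e^{-KN}$ for small $\delta$.
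\end{proof}

\subsection{Proof of Proposition \ref{prop:decomp}}

Let $t\le1$. Given $\vt$, let $X'\sim\mu_{t,\vt}$ and $\vt'=\vt+(2-t)X'+\sqrt{2-t}\,G'$, with a new Gaussian matrix $G'$. Then $\mu_{t,\vt}=\E\mu_{2,\vt'}$. If $\vt$ is distributed as $\vt_t$, then $\vt'$ is distributed as $\vt_2$. Call $\vt$ \emph{good} if
$$\E[Q(\vt')\,|\,\vt]\le C'N\qquad\text{and}\qquad\|a_t(\vt)\|\le\frac{\delta\sqrt N}{16\sqrt{2k}} .$$
Here $C'$ is a large absolute constant, and $\delta$ is given by Lemma \ref{lem:sub} with parameters $k$, $K+2$, $3C'$. By Lemmas \ref{lem:bary} and \ref{lem:Q}, $\vt_t$ is good with probability at least $3/4$ when $t\le t_0(k,K)$.

\emph{Step 1: good tilts.} Fix a good $\vt$. Let $f$ be the density of $\mu_{t,\vt}$, and let $\Lambda(h)=\log\int e^{\langle h,x\rangle}f(x)\,dx$. We have $\Cov\mu_{t,\vt}\succeq\E\Sigma(\vt')$. Also, $P_T$ is dominated by the sum of the projections $\theta\mapsto UU^\top\theta$ and $\theta\mapsto\theta VV^\top$. By the concavity of the logarithm,
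$$\log\det\Cov f_T\ge\E\tr\big(P_T\log\Sigma(\vt')\big)\ge-2kC'N .$$
Theorem \ref{thm:slicing} gives $\sup f_T\le e^{CkN}$ for all $(U,V)$.

Let $\mathcal B_T$ be the set of points at which $Q\le3C'N$ but $\Sigma$ is not bounded below by $\delta$ on $T$. By Lemma \ref{lem:sub}, Fubini's theorem and Markov's inequality, $\bp(\vt'\in\mathcal B_T)\le e^{-2N}$ for $(U,V)$ outside a set $\Omega$ of measure at most $e^{-KN}$. Fix such a pair, and let $|h|\le\sqrt N$. Shifting $G'$ and using Cauchy--Schwarz,
$$\bp(\vt'+h\in\mathcal B_T)\le e^{|h|^2/2}\,\bp(\vt'\in\mathcal B_T)^{1/2}\le1/4 .$$
By Lemma \ref{lem:Q}, $Q(\vt'+h)\le3C'N$ with probability at least $1/2$. So $\Sigma(\vt'+h)$ is bounded below by $\delta$ on $T$ with probability at least $1/4$. For $h\in T$ with $|h|\le\sqrt N$, Jensen's inequality and Taylor's formula now give
$$\Lambda(h)-\langle h,a_t(\vt)\rangle\ge\E\int_0^1(1-r)\langle\Sigma(\vt'+rh)h,h\rangle\,dr\ge\delta|h|^2/8 .$$
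By convexity, and since $|\langle h,a_t\rangle|\le\sqrt{2k}\,|h|\,\|a_t\|$, we conclude that
\begin{equation}\label{eq:laplace}
\Lambda(h)\ge\delta\sqrt N|h|/16-N\qquad\text{for all }h\in T .
\end{equation}

\emph{Step 2: nearby tilts.} Let $|h_0|\le\sqrt{tN}$. We show that $\mu_{t,\vt+h_0}$ is $t$-regular with $\kappa=\delta/100$. Let $f'$ be its density and $\Lambda'$ its logarithmic Laplace transform. Since $\nabla^2\Lambda\preceq I/t$,
$$\int\sqrt{ff'}=e^{\Lambda(h_0/2)-\Lambda(h_0)/2}\ge e^{-N},\qquad\int f^2/f'=e^{\Lambda(h_0)+\Lambda(-h_0)}\le e^N .$$
Put $m=\dim T\le2kN$. The first inequality and \eqref{eq:sqrt} give
$$e^{-N}\le\int\sqrt{f_Tf'_T}\le2^m(\sup f_T/\sup f'_T)^{1/2},$$
which proves (R1). The second inequality, Cauchy--Schwarz and \eqref{eq:laplace} give, for $(U,V)\notin\Omega$ and $h\in T$,
$$\Lambda'(h)\ge2\Lambda(h/2)-N\ge\delta\sqrt N|h|/16-3N .$$
In particular, every $p\in T$ with $|p|\le4\kappa\sqrt N$ is interior to the support of $f'_T$. Write $f'_T=e^{-\psi}\sup f'_T$, and let $2h$ be a subgradient of $\psi$ at $p$. Using \eqref{eq:sqrt} again,
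$$e^{-3N}\le e^{\Lambda'(h)-\langle h,p\rangle}\le e^{-\psi(p)/2}\int e^{\psi/2}f'_T\le2^me^{-\psi(p)/2} .$$
This proves (R2).

\emph{Step 3: the mixture.} Let $\cG_t$ be the set of $x\in\cK$ for which $tx+\sqrt t\,G$ is good with probability at least $1/2$. Then $\mu'(\cG_t)\ge1/2$. Let $\mathcal A$ be the event that $\vt_t$ lies within distance $\sqrt{tN}$ of the closed set of good points. For $x\in\cD_t$ we have $\bp(\mathcal A\,|\,X=x)\ge1/2$. The mixture $\mu(\cK)\,\E[\one_{\mathcal A}\,\mu_{t,\vt_t}]$ has density $\one_\cK(x)\bp(\mathcal A\,|\,X=x)$ with respect to $\mu$, and so it has the required properties. \qed

\section{Transport between fibers}

In this section $f$ is the density of a $t$-regular measure, $t\le1$, and $(U,V)\notin\Omega$. Constants may depend on $k$ and $K$.

Let $p\in T$ with $|p|\le2\kappa\sqrt N$, let $\theta\in T$ be a unit matrix, and put $p_1=p+2\kappa\sqrt N\theta$. Let $0\le F\le e^{KN}$ on $\cK$, with $q=\int_pFf>0$. Let $X_0$ have density $Ff/q$ on the fiber over $p$, and let $X_1$ have density $f/f_T(p_1)$ on the fiber over $p_1$. Couple their $T^\perp$-components optimally, and put $Z=(X_1-X_0)/(2\kappa\sqrt N)$. Then $P_TZ=\theta$.

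For $0\le r\le\kappa\sqrt N$, let $g_r$ be the density of $X_0+rZ$ on the fiber over $p+r\theta$, and let $\alpha=r/(2\kappa\sqrt N)$. By Theorem \ref{thm:mccann} and strong log-concavity, almost surely
\begin{equation}\label{eq:interp}
\frac{g_r}f(X_0+rZ)\le\Big(\frac{F(X_0)}q\Big)^{1-\alpha}f_T(p_1)^{-\alpha}\,e^{-t\alpha(1-\alpha)|X_1-X_0|^2/2}.
\end{equation}
By Jensen's inequality, the expected logarithm of the left side is at least $-\log\sup f_T$. Taking $\alpha=1/2$ and using (R1) and (R2), we obtain
\begin{equation}\label{eq:speed}
\E|Z|^2\le\frac Ct\Big(1+\frac1N\log_+\frac1q\Big).
\end{equation}
We record two consequences, one for infinitesimal moves and one for finite moves.

\begin{lem}\label{lem:grad}
Let $F$ be smooth and positive, with $F\le e^{KN}$ on $\cK$. Put $q(p)=\int_pFf$ and $J(p)=\int_p|\nabla\log F|^2Ff$. Then $q$ is Lipschitz on the ball $|p|\le2\kappa\sqrt N$, and almost everywhere on it
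$$|\nabla q|\le C\sqrt N\,q+C\sqrt{(q+e^{-KN})J/t}.$$
\end{lem}

\begin{proof}
We have $q(p+r\theta)\ge\E\,(Ff/g_r)(X_0+rZ)$ and $\E\log(F(X_0)/q(p))\ge-\log f_T(p)$. Jensen's inequality, \eqref{eq:interp} and (R2) give
$$\log q(p+r\theta)-\log q(p)\ge\E\big[\log F(X_0+rZ)-\log F(X_0)\big]-Cr\sqrt N .$$
Since $\cK$ is compact, $\log q$ is Lipschitz. Letting $r\to0$ yields $-\partial_\theta q\le C\sqrt Nq+(qJ\,\E|Z|^2)^{1/2}$. Now use \eqref{eq:speed} and the inequality $q\log_+(1/q)\le KN(q+e^{-KN})$.
\end{proof}

\begin{lem}\label{lem:move}
Let $\beta=C/\sqrt t$ with $C$ large enough. Let $p,\theta$ be as above, and let $r$ be a random number in $[0,b]$, where $b\le\kappa\sqrt N$. Let $\Phi$ and $\Phi_r$ be nonnegative functions. Suppose that for every fixed $A\in p+T^\perp$, and every fixed $Z$ with $P_TZ=\theta$ and $|Z|\le\beta$, we have $\bp_r(\Phi_r(A+rZ)\ge\Phi(A))\ge1/2$. Then
$$\int_p\Phi f\le4e^{Cb\sqrt N}\,\E_r\int_{p+r\theta}\Phi_rf+e^{-KN}\sup\Phi .$$
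\end{lem}

\begin{proof}
Let $0<h<\sup\Phi$, and take $F=\one_{\{\Phi>h\}}$. Suppose that $q\ge e^{-KN}$. Then $\bp(|Z|\le\beta)\ge1/2$ by \eqref{eq:speed}. Since $q\le\sup f_T$, \eqref{eq:interp} and (R2) give $g_r\le e^{Cb\sqrt N}f/q$. Hence
$$\frac14\le\bp\big(\Phi_r(X_0+rZ)>h\big)\le\frac{e^{Cb\sqrt N}}q\,\E_r\int_{p+r\theta}\one_{\{\Phi_r>h\}}f .$$
This bounds $q$ unless $q<e^{-KN}$. Integrate in $h$.
\end{proof}

\section{Counting the small singular values}

Throughout this section, constants may depend on $\lambda$.

\begin{prop}\label{prop:count}
Let $N=n$, $k=1$ and $\lambda\ge1$, and let $K$ be large in terms of $\lambda$. If $A$ has a $t$-regular law, $t\le1$, then for all $\eta>0$,
$$\log\E e^{\lambda\cN_A(\eta)}\le C\big(1/t+\eta\sqrt N\log(2+\sqrt N/\eta)\big).$$
\end{prop}

\begin{proof}
Since $\cN_A(\eta)\le N$ increases with $\eta$, we may assume that $1/N\le\eta\le\eta_1:=\kappa\sqrt N/4$. Write $\cN=\cN_A(\eta)$. Let $\Psi=e^{\lambda'\cN}$ with $0\le\lambda'\le\lambda$, and put $\E_\Psi[\,\cdot\,]=\E[\Psi\,\cdot\,]/\E\Psi$. Consider the Stieltjes transform
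$$m(\zeta)=\tr(H-\zeta)^{-1}=\sum_j\frac{2\zeta}{\sigma_j^2-\zeta^2}.$$

\emph{Step 1: the real part.} We show that on the circle $|\zeta-i\eta|=\eta/2$,
\begin{equation}\label{eq:re}
\eta\,|\E_\Psi\re m(\zeta)|\le C\Big(\eta\sqrt N+1+\sqrt{\E_\Psi\cN/t}\Big).
\end{equation}
Let $E=\re\zeta$. Given $A$, let $w$ have the density \eqref{eq:kernel}, with $\im\zeta$ in place of $\eta$. Let $\Gamma$ be its covariance and $g=\tr\Gamma$. Since $|\sigma\pm\zeta|^2\asymp\sigma^2+\eta^2$,
$$g\asymp\cN/\eta^2,\qquad\tr\Gamma^2\le4g/\eta^2,\qquad|m(\zeta)|\le C\eta g .$$
As $A$ is square, $\E_w|\xi|^2=\E_w|\omega|^2=g/2$. The matrix $\theta=2\xi\omega^\top/|w|^2$ lies in $T$ and has norm at most $1$. A direct computation gives
$$\partial_\theta S_E=\langle(H-E)w,w\rangle+E\,\frac{(|\xi|^2-|\omega|^2)^2}{|w|^2}.$$
The first term has mean $\re m(\zeta)$ and variance at most $2g$. The second is at most $\eta\big||\xi|^2-|\omega|^2\big|$ in absolute value. Therefore
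\begin{equation}\label{eq:fluct}
\E_w|\partial_\theta S_E-\re m(\zeta)|\le C\sqrt g .
\end{equation}

Let $\chi(p)=\min\big(1,(2-|p|/(\kappa\sqrt N))_+\big)$. By Chebyshev's inequality, both $|\xi|^2$ and $|\omega|^2$ lie in $[g/4,g]$, except with probability $C/(g\eta^2)$. In that case $|P_TA|\le|Av|+|A^\top u|\le4\sqrt{2S_E/g}+2\eta$. Since $\E_wS_E\le N$, Markov's inequality gives
\begin{equation}\label{eq:cut}
|m(\zeta)|\;\bp_w\big(\chi(P_TA)\ne1\big)\le C\eta g\Big(\frac1{g\eta^2}+\frac1g\Big)=C(1/\eta+\eta).
\end{equation}

Put $F=N^{-N}\Psi\prod_j|\sigma_j^2-\zeta^2|$. Then $F\le C^N$ on $\cK$, and $|\nabla\log F|^2\le C\cN/\eta^2$. Define $q$ and $J$ as in Lemma \ref{lem:grad}, and let
$$d\mathfrak m=N^N(2\pi)^{-N}e^{-S_E-(\im\zeta)^2|w|^2/2}\,dp\,dw .$$
Thus $q\,d\mathfrak m$ is the law of $(P_TA,w)$ weighted by $\Psi$. In particular, $\int q\,d\mathfrak m=\E\Psi\ge1$ and $\int J\,d\mathfrak m\le C\eta^{-2}\E\Psi\cN$. By \eqref{eq:mass} and polar coordinates, $\mathfrak m$ has total mass at most $C^N$, and the set $\{(u,v)\in\Omega\}$ has mass at most $C^Ne^{-KN}$. By (R1), $q\le C^N$. None of the constants in this paragraph depends on $K$. We may therefore fix $K$ so large that
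\begin{equation}\label{eq:exc}
F\le e^{KN}\text{ on }\cK,\qquad e^{-KN}\int d\mathfrak m\le1,\qquad\E\big[\Psi|m(\zeta)|\one_\Omega(u,v)\big]\le1 .
\end{equation}
Integrating by parts in $p$, and then using Lemma \ref{lem:grad} and Cauchy--Schwarz,
$$\big|\E[\Psi\one_{\Omega^c}\chi\,\partial_\theta S_E]\big|=\Big|\int\one_{\Omega^c}\,\partial_\theta(\chi q)\,d\mathfrak m\Big|\le C\sqrt N\,\E\Psi+\frac C{\eta\sqrt t}\sqrt{\E\Psi\cdot\E\Psi\cN}.$$
Together with \eqref{eq:fluct}, \eqref{eq:cut} and \eqref{eq:exc}, this proves \eqref{eq:re}.

\emph{Step 2: integration over the scales.} The function $\E_\Psi\re m$ is harmonic, so \eqref{eq:re} bounds its gradient at $i\eta$. Differentiating $2\cN/\eta=\im m(i\eta)$ gives $\cN-\eta\,\partial_\eta\cN=-\frac12\eta^2\re m'(i\eta)$. Hence, for every $\gamma\in(0,1]$,
\begin{equation}\label{eq:ode}
\E_\Psi\big[(1-\gamma)\cN-\eta\,\partial_\eta\cN\big]\le C\eta\sqrt N+\frac C{\gamma t}.
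\end{equation}
Fix $\eta_0\in[1/N,\eta_1]$. For $0\le r\le r_1:=\log(\eta_1/\eta_0)$, take
$$\eta=\eta_0e^r,\qquad\gamma=e^{-r/2},\qquad\lambda'=\lambda\exp(2-r-2e^{-r/2})\le\lambda\min(1,e^{2-r}).$$
Then $\partial_r\log\lambda'=\gamma-1$. By \eqref{eq:ode}, $\phi(r)=\log\E\Psi$ satisfies $-\phi'(r)\le C(\eta_0\sqrt N+e^{-r/2}/t)$. Also $\phi(r_1)\le Ce^{-r_1}N\le C\eta_0\sqrt N$. Integrating gives the required bound on $\phi(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By \eqref{eq:inter}, we may append independent Gaussian columns and assume that $n=N$. We may also assume that $N$ is large. Put $h=1+\eta\sqrt N\log(2+\sqrt N/\eta)$. It suffices to prove that $\bp(\cN_A(\eta)\ge x)\le Ce^{-2\lambda x}$ for $C'h\le x\le N$, where $C'$ is a large constant.

Apply Proposition \ref{prop:count} with $3\lambda$ in place of $\lambda$. Together with Proposition \ref{prop:decomp}, \eqref{eq:conc} and \eqref{eq:ball}, it gives, for $t\le t_0$,
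$$\bp(\cN_A(\eta)\ge x)\le2e^{-3\lambda x+C(h+1/t)}+Ce^{-c\sqrt{N/t}}+e^{-N}.$$
The choice $1/t=x/(2C)$ proves the claim for $x\le\gamma N$, with a small $\gamma=\gamma(\lambda)$.

If $\cN_A(\eta)\ge x\ge\gamma N$, then at least $x/2$ singular values are at most $\eta\sqrt{2/\gamma}$. Delete $\lceil x/2\rceil-1$ columns. By \eqref{eq:inter} and Proposition \ref{prop:tall}, this event has probability at most $C^N(\eta\sqrt{2/(\gamma N)})^{x/2}$. Since $\eta\le2\sqrt N/C'$, this is at most $e^{-2\lambda x}$ when $C'$ is large.
\end{proof}

\section{The rectangular case}

We now prove the following estimate. With $\cE=\R^{N\times n}$, it gives Theorem \ref{thm:main} whenever $d\ge\log N$.

\begin{prop}\label{prop:weak}
There are absolute constants $C,C_0,c>0$ such that, for every $\eps\in(0,1]$ and every Borel set $\cE$,
$$\bp\big(\sigma_n(A)\le\eps s,\ A\in\cE\big)\le(C\eps)^d\Big[\min(N,1/\eps)^{C_0}\,\bp\big(\dist(A,\cE)\le s\big)^{1/2}+e^{-c\sqrt N}\Big].$$
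\end{prop}

We will move the smallest singular value up to a point $E$ of order $s$. The Jacobian at the new matrix is small if other singular values end up close to $E$. The next lemma says that at speed $\beta$ only about $\beta^2$ of them can follow $E$.

\begin{lem}\label{lem:follow}
Let $0<\eta\le b$ and $|Z|\le\beta$. Suppose that $A_E=A+EZ$ satisfies $\cN_{A_E}(b)\le y$ for all $E\in[b,2b]$. Then for at least half of the $E\in[b,2b]$,
$$\det(A_E^\top A_E+b^2)\le e^{Cy}(b/\eta)^{C\min(y,\beta^2)}\prod_j\big|\sigma_j(A_E)^2-(E+i\eta)^2\big| .$$
\end{lem}

\begin{proof}
Let $\varphi(x)=\log_+(b/\max(|x|,\eta))$, so that $\varphi\le\log(b/\eta)$ and $\int\varphi\le2b$. Treating the cases $\sigma\ge4b$ and $\sigma\le4b$ separately, we see that
$$\log\frac{\sigma^2+b^2}{|\sigma^2-(E+i\eta)^2|}\le\frac{Cb^2}{\sigma^2+b^2}+\varphi(\sigma-E).$$
Put $x_j(E)=\sigma_j(A_E)-E$. The term $\varphi(x_j)$ vanishes unless $\sigma_j\le3b$, so only the smallest $10y$ singular values contribute. In particular, $\sum_j\varphi(x_j)\le10y\log(b/\eta)$.

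On the other hand, $\sum_j\dot\sigma_j^2\le\beta^2$ almost everywhere, and $1\le\dot\sigma_j^2-2\dot x_j$ because $\dot x_j=\dot\sigma_j-1$. Since $|\int\varphi(x_j)\dot x_j\,dE|\le2b$,
$$\frac1b\int_b^{2b}\sum_j\varphi(x_j)\,dE\le\beta^2\log(b/\eta)+40y .$$
Markov's inequality finishes the proof.
\end{proof}

For the rest of this section $k=1$, and $K$ is a large absolute constant, chosen in the next proof.

\begin{lem}\label{lem:push}
Let $\nu$ be $t$-regular, $t\le1$, and let $\beta=C/\sqrt t$ be as in Lemma \ref{lem:move}. Let
$$\frac1N\le b\le\frac{cd}{\sqrt N},\quad0<\delta\le b,\quad y\ge1,\quad\max(y,d)\le x\le N,\quad\eta=\max\big(\delta,b\sqrt{x/N}\big).$$
Let $\cE\subset\cK\cap\{\sigma_n\le\delta\}$, and suppose that $\cN_A(b)\le y$ on the $C\beta b$-neighborhood $\cE'$ of $\cE$. Then
$$\nu(\cE)\le(\delta/b)^d\Big[e^{C(x+\beta\sqrt y)}(b/\eta)^{C\min(y,\beta^2)}\,\nu(\cE')+e^{-N}\Big].$$
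\end{lem}

\begin{proof}
For $r>0$, let $\cW_r$ be the set of pairs $(w,p)$, with $p\in T_{u,v}$, such that
$$r|\xi|,\ r|\omega|\in\big[5\sqrt x,\ 5\sqrt x(1+\eta/b)\big],\qquad S_0(p,w)\le110N,\qquad|u^\top pv|\le5r .$$
On $\cW_r$ we have $|p|\le Cr\sqrt{N/x}$.

\emph{Step 1: marking.} Fix $A\in\cE$, and let $w$ have the density \eqref{eq:kernel} with $\zeta=i\delta$. Write $w=w_0+\delta^{-1}(g_1u_n,g_2v_n)$, where $u_n,v_n$ are singular vectors for $\sigma_n$, and $w_0=(\xi_0,\omega_0)$ has $\xi_0\perp u_n$ and $\omega_0\perp v_n$. Then $w_0,g_1,g_2$ are independent Gaussians, and $g_1,g_2$ have variance in $[1/2,1]$. In the singular bases one checks that
$$\E\delta^2|w_0|^2\le3x,\qquad\E|Hw_0|^2\le2N,\qquad\E(\xi_0^\top A\omega_0)^2\le x/\delta^2 .$$
So with probability at least $1/2$ we have $\delta^2|w_0|^2\le25x$, $|Hw_0|^2\le20N$ and $|\xi_0^\top A\omega_0|\le3\sqrt x/\delta$. For such $w_0$, the pair $(w,P_TA)$ lies in $\cW_\delta$ as soon as each $g_i$ lies in a certain subinterval of $[0,10\sqrt x]$ of length at least $\eta/b$. Hence $\bp_w((w,P_TA)\in\cW_\delta)\ge(\eta/b)^2e^{-Cx}$.

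Let $f$ be the density of $\nu$. Put $\Phi(A)=\one_\cE(A)\det(A^\top A+b^2)\le(CN)^n$ and $d\mathfrak m=(2\pi)^{-(N+n)/2}e^{-S_0}\,dp\,dw$. On $\cE$ we have $\det(A^\top A+\delta^2)\le2(\delta/b)^2\Phi(A)$. Therefore
\begin{equation}\label{eq:source}
\nu(\cE)\le e^{Cx}\frac{\delta^{d+1}}{\eta^2}\int_{\cW_\delta}\Big[\int_p\Phi f\Big]d\mathfrak m
=e^{Cx}\frac{\delta^d}{\eta}\int_{\cW_\eta}\Big[\int_{\delta p/\eta}\Phi f\Big]d\mathfrak m .
\end{equation}
The equality is the substitution $(w,p)\mapsto(\eta w/\delta,\delta p/\eta)$. It preserves $S_0$, and its Jacobian is $\eta/\delta$ because $\dim T=N+n-1$. The constant $C$ in \eqref{eq:source} does not depend on $K$.

\emph{Step 2: two moves.} Let $(w,p)\in\cW_\eta$ with $(u,v)\notin\Omega$. If $c$ is small, then $|p|\le Cb\sqrt{N/d}\le\kappa\sqrt N$, and the factors $e^{Cb\sqrt N}$ from Lemma \ref{lem:move} are at most $e^d$. By the definition of $\eta$, either $\delta p/\eta=p$ or $|p|\le Cb$.

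We apply Lemma \ref{lem:move} twice. The first move, which is omitted if $\eta=\delta$, goes from $\delta p/\eta$ to $p$. It replaces $\Phi$ by its supremum over open balls of radius $C\beta b$. The second goes from $p$ to $p+Euv^\top$, with $E$ uniform in $[b,2b]$. Put $\zeta=E+i\eta$. By \eqref{eq:lip} and Lemma \ref{lem:follow}, the result is
\begin{equation}\label{eq:moved}
\int_{\delta p/\eta}\Phi f\le D\;\E_E\int_{p+Euv^\top}\one_{\cE'}\prod_j|\sigma_j^2-\zeta^2|\,f\;+\;C^Ne^{-KN}N^n,
\end{equation}
where $D=e^{C(x+\beta\sqrt y)}(b/\eta)^{C\min(y,\beta^2)}$. The constant in the last term does not depend on $K$. If $(u,v)\in\Omega$, the left side is at most $C^NN^n$ by (R1).

\emph{Step 3: removing the mark.} On $\cW_\eta$ we have $\eta^2|w|^2\le Cx$, and
$$S_E(p+Euv^\top,w)=S_0(p,w)+(E^2+E\,u^\top pv)(|\xi|-|\omega|)^2\le S_0(p,w)+Cx .$$
The density \eqref{eq:kernel} integrates to one, and $|\zeta|\ge b$. So the $\mathfrak m$-integral over $\cW_\eta$ of the main term in \eqref{eq:moved} is at most $De^{Cx}b^{1-d}\nu(\cE')$. Its contribution to \eqref{eq:source} is at most $(\delta/b)^d(b/\eta)De^{Cx}\nu(\cE')$, which has the required form.

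By \eqref{eq:mass} and polar coordinates, $\mathfrak m(\cW_\eta)\le C^NN^{-(N+n)/2}\eta/b^2$. By rotation invariance, a proportion at most $e^{-KN}$ of this mass has $(u,v)\in\Omega$. The remaining contributions to \eqref{eq:source} are thus at most $C^Ne^{-KN}\delta^dN^{-(d-1)/2}b^{-2}$, with $C$ independent of $K$. This is at most $e^{-N}(\delta/b)^d$ when $K$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
We will choose absolute constants $\gamma$ small, $\lambda$ large and $\rho$ small, in this order. The claim is trivial for $\eps>\rho$. So let $\delta=\eps s\le b:=\rho s$. By \eqref{eq:ball} we may assume that $\cE\subset\cK$.

Put $t_j=4^{-j}t_0$, $\Delta_j=\sqrt{N/t_j}$ and $\beta_j=C/\sqrt{t_j}=C\Delta_j/\sqrt N$. We stop at the first $j$ with $\Delta_j\ge2RN$, for which $\cD_{t_j}=\cK$. Thus $\sqrt N\le\Delta_j\le4RN$ and $\beta_j^2\le C\Delta_j$. For $1\le i\le n$, let $\cE_{j,i}$ be the set of $A\in\cE$ such that $\sigma_n(A)\le\delta$, $i-1\le\cN_A(s)\le i$, and $j$ is the first index with $A\in\cD_{t_j}$. Let $\cE'_{j,i}$ be its $C\beta_jb$-neighborhood. By \eqref{eq:lip}, on $\cE'_{j,i}$ we have
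\begin{equation}\label{eq:level}
i/2-1-C\rho^2\beta_j^2\le\cN_A(s)\le y:=\min(n,\,2i+C\rho^2\beta_j^2).
\end{equation}
We integrate Lemma \ref{lem:push} over the mixture of Proposition \ref{prop:decomp}. This shows that its conclusion holds for $\mu(\cE_{j,i})$ and $\mu(\cE'_{j,i})$, up to a factor $2$. There are at most $CN^2$ pairs $(j,i)$, so the terms $e^{-N}$ contribute at most $(C\eps)^de^{-N/2}$ in total. It remains to sum the main terms.

For $j=0$ take $x=\max(y,d)$. Here $\beta_0$ is an absolute constant and $b/\eta\le\min(N,1/\eps)$. For small $\rho$, the set $\cE'_{0,i}$ lies within distance $s$ of $\cE$. By Cauchy--Schwarz, \eqref{eq:level} and Theorem \ref{thm:count},
$$\mu(\cE'_{0,i})\le C_\lambda^de^{-\lambda i}\,\bp(\dist(A,\cE)\le s)^{1/2}.$$
This is multiplied by $(\eps/\rho)^de^{C(d+i)}\min(N,1/\eps)^{C_0}$, where $C_0=C\beta_0^2$. For large $\lambda$, the sum over $i$ gives the first term of the proposition.

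For $j\ge1$ take $x=\max(y,d,\gamma\Delta_j)\le N$. Then $\log(b/\eta)\le\log(N/(\gamma\Delta_j))$, and so $\beta_j(1+\log(b/\eta))\le C_\gamma\sqrt{\Delta_j}$. Since $\min(y,\beta_j^2)\le\beta_j\sqrt y$, the factor in front of $\mu(\cE'_{j,i})$ is at most
$$(\eps/\rho)^d\exp\big(Cx+C_\gamma\sqrt{\Delta_jy}\big)\le(\eps/\rho)^d\exp\big(Cd+C\gamma\Delta_j+C'_\gamma(i+\rho^2\Delta_j)\big).$$
For small $\rho$, the set $\cE'_{j,i}$ is at distance at least $\Delta_{j-1}/2$ from $\cG_{t_{j-1}}$. Cauchy--Schwarz, \eqref{eq:conc}, \eqref{eq:level} and Theorem \ref{thm:count} give
$$\mu(\cE'_{j,i})\le C_\lambda^d\exp\big(-c\Delta_j-\lambda i+C\lambda\rho^2\Delta_j\big).$$
With $\gamma,\lambda,\rho$ chosen in the stated order, the product is at most $(C\eps)^de^{-i-c\Delta_j/2}$. The sum over $i$ and $j\ge1$ gives the second term.
\end{proof}

\section{The square and almost square case}

It remains to prove Theorem \ref{thm:main} for $d\le\log N$. Here Proposition \ref{prop:weak} loses a power of $\eps$, caused by a bounded number of singular values which follow the smallest one. We remove this loss by finding a gap in the spectrum and moving all singular values below the gap together. Note that $s\le1$ in this range. Put $k_0=\lceil C_0\rceil+2$.

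\begin{lem}\label{lem:k0}
Let $d\le\log N$ and $\tau(A)=\min(s,\sigma_{(k_0)}(A))$. For all $\lambda\ge1$ and $\delta>0$,
$$\E\Big[e^{\lambda\cN_A(s)}\,\one\big\{\tau(A)\le\delta s,\ \cN_A(s)\le2N^{1/4}\big\}\Big]\le C_\lambda^d\,\delta^{d+1}.$$
\end{lem}

\begin{proof}
For $\delta\ge1$ this follows from Theorem \ref{thm:count}. Let $\delta<1$, and delete $k_0-1$ columns of $A$. The resulting matrix $A'$ has parameters $d'=d+k_0-1\ge d+C_0+1$ and $s'\ge s$. If $\tau(A)\le\delta s$ and $\cN_A(s)\ge i$, then $\sigma_{(1)}(A')\le\delta s'$ and $\cN_{A'}(s')\ge i-k_0$, by \eqref{eq:inter}. By Proposition \ref{prop:weak}, \eqref{eq:lip} and Theorem \ref{thm:count}, this has probability at most
$$C_\lambda^d\,\delta^{d+1}\big(e^{-(\lambda+1)i}+e^{-c\sqrt N}\big).$$
Multiply by $e^{\lambda(i+1)}$ and sum over the integers $0\le i\le2N^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d\le\log N$]
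Let $K$ be large in terms of $k_0$. For each $k<k_0$, apply Proposition \ref{prop:decomp} with $t=t_0(k,K)$, and call the resulting sets $\cG^{(k)}$ and $\cD^{(k)}$. Let $\beta\ge1$ be the largest of the corresponding constants in Lemma \ref{lem:move}, and put $L=4\beta\sqrt{k_0}$. The numbers $K,\beta,L$ are absolute constants. Let $\eps\le1$.

\emph{Step 1: reductions.} We may discard each of the following events, because its intersection with $\{\sigma_n\le\eps s\}$ has probability at most $(C\eps)^d$.
\begin{enumerate}
\item $A\notin\cK$. This follows from \eqref{eq:ball}.
\item $\cN_A(s)>N^{1/4}$, or $\dist(A,\cG^{(k)})>\sqrt N$ for some $k$. By Theorem \ref{thm:count} and \eqref{eq:conc}, the $s$-neighborhood of this event has probability at most $N^{-2C_0}$, so Proposition \ref{prop:weak} applies.
\item $\tau(A)\le L^{k_0+1}\eps s$. This follows from the previous item and Lemma \ref{lem:k0}.
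\item $\sigma_{(2)}(A)\le e^{-C'N}$, with $C'$ large. Indeed, \eqref{eq:svd} with $k=2$ and Theorem \ref{thm:slicing} give $\bp(\sigma_n\le\eps s,\ \sigma_{(2)}\le\delta,\ A\in\cK)\le C^N\eps^d\delta$ for $\delta\le1$.
\end{enumerate}
Put $b_j=L^{-j}s$. Fewer than $k_0$ singular values are smaller than $\tau(A)$. So one of the $k_0$ highest intervals $(b_j,b_{j-1})$ that lie below $\tau(A)$ contains no singular value, and for it $\tau(A)\le L^{k_0+1}b_j$. By items 3 and 4, $b_j\ge\eps s$ and $1\le j\le CN$. It is therefore enough to bound, for such $j$ and for $1\le k<k_0$, the measure of
$$\cE_{j,k}=\big\{A\in\cD^{(k)}:\sigma_{(1)}\le\eps s,\ \sigma_{(k)}\le b_j,\ \sigma_{(k+1)}\ge Lb_j,\ \tau\le L^{k_0+1}b_j,\ \cN_A(s)\le N^{1/4}\big\}.$$
We compare this set with
$$\cE'_{j,k}=\big\{A:\sigma_{(k)}\le b_j<\sigma_{(k+1)},\ \tau\le2L^{k_0+1}b_j,\ \cN_A(s)\le2N^{1/4}\big\}.$$

\emph{Step 2: moving $k$ singular values.} Write $b=b_j$, and let $a,a'\in[0,b]^k$ be increasing. Let $A=p(a)+B\in\cE_{j,k}$, and let $A'=p(a')+B'$ satisfy $|A'-A|\le\beta\sqrt k\,b\le Lb/4$. All singular values of $B'$ are then at least $2b$, and $A'\in\cE'_{j,k}$ by \eqref{eq:lip}. By \eqref{eq:lip} again,
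$$\prod_i|\det(B^\top B-a_i^2)|\le\det(B^\top B+b^2)^k\le e^{C+C\cN_{A'}(s)}\prod_i|\det(B'^\top B'-a_i'^2)| .$$
Let $\nu$ be one of the regular measures for this $k$, with density $f$, and let $(U,V)\notin\Omega$. Lemma \ref{lem:move} and the bound $b\sqrt N\le d$ give
\begin{multline*}
\int_{p(a)}\one_{\cE_{j,k}}\prod_i|\det(B^\top B-a_i^2)|\,f\\
\le C^d\int_{p(a')}\one_{\cE'_{j,k}}e^{C\cN_A(s)}\prod_i|\det(B^\top B-a_i'^2)|\,f+e^{-KN}(C''N)^{kn}.
\end{multline*}
For $(U,V)\in\Omega$, the left side is at most $(C''N)^{kn}$ by (R1). Also $c_k\le(C''/N)^{kn}$. Here $C''$ does not depend on $K$.

We integrate this inequality against $\varpi(a)\,da$ over $\{a_1\le\eps s,\ a_k\le b\}$, average it against $\varpi(a')\,da'$ over $\{a'_k\le b\}$, and average over $(U,V)$. The ratio of the $\varpi$-masses of these two regions is at most $(C\eps s/b)^d$. Indeed, after dividing all coordinates by $b$, the first mass is at most $(\eps s/b)^d$ and the second is at least $c2^{-kd}$. Applying \eqref{eq:svd} on both sides, we obtain for large $K$
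$$\nu(\cE_{j,k})\le(C\eps L^j)^d\int_{\cE'_{j,k}}e^{C\cN_A(s)}\,d\nu+e^{-N}\eps^d .$$

\emph{Step 3: summation.} Integrate over the mixture, and apply Lemma \ref{lem:k0} with $\delta=2L^{k_0+1-j}$. This gives
$$\mu(\cE_{j,k})\le(C\eps)^dL^{-j}+2e^{-N}\eps^d .$$
The sum over $k<k_0$ and $j\le CN$ is at most $(C\eps)^d$, which proves \eqref{eq:main}.
\end{proof}

\section{Optimality}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The nuclear norm $\sum_j\sigma_j$ is convex, and it is invariant under orthogonal transformations on both sides. So $A=W/\alpha$ is isotropic and log-concave for some $\alpha>0$. Write $\sigma_j=\sigma_j(W)$. By homogeneity, $\E\sum_j\sigma_j=Nn$. Hence $\E|W|^2\ge N^2n$ and $\alpha\ge\sqrt N$. The singular values have density proportional to
\begin{equation}\label{eq:gas}
\prod_je^{-\sigma_j}\sigma_j^{d-1}\prod_{i<j}(\sigma_i^2-\sigma_j^2),\qquad\sigma_1>\dots>\sigma_n>0 .
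\end{equation}
Given the others, $\sigma_n$ has a density equal to $\sigma_n^{d-1}$ times a nonincreasing function. Thus $\bp(\sigma_n\le\eps r)\ge\eps^d\,\bp(\sigma_n\le r)$ for $\eps\le1$, and it suffices to prove that $\bp(\sigma_n(A)\le Cs)\ge c$. If $N/d$ is bounded, this follows from $\sigma_n(A)\le|Ae_1|$. We therefore assume that $\ell=\log(2N/d)$ is large.

Write $\cN=\cN_W(\eta)$. The Hessian of minus the logarithm of \eqref{eq:gas} dominates the form
$$\sum_{i<j}\frac{2(x_i^2+x_j^2)}{(\sigma_i+\sigma_j)^2}\ge\sum_{i<n}\frac{x_i^2}{2\sigma_i^2}.$$
By the Brascamp--Lieb inequality, the sum of the first $n-1$ terms of $\cN$ has variance at most $8\E\cN$. Consequently,
\begin{equation}\label{eq:second}
\E\cN^2\le C(1+\E\cN)^2 .
\end{equation}

Put $g_i=1/(\sigma_i^2+\eta^2)$. Integration by parts in \eqref{eq:gas} against the vector field $(\sigma_ig_i)_i$ gives
$$\E\sum_i\sigma_ig_i=\E\Big[\sum_i\partial_i(\sigma_ig_i)+(d-1)\sum_ig_i+2\eta^2\sum_{i<j}g_ig_j\Big]\le\frac{\E[d\cN+\cN^2]}{\eta^2}.$$
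Let $h(\eta)=(d+\E\cN)/\eta$ and $J(\eta)=\E\sum_i1/(\sigma_i+\eta)$. Since $1/(\sigma_i+\eta)\le(\sigma_i+\eta)g_i$, the last display and \eqref{eq:second} give $J\le Ch^2+h$. For $\eta\le N$, Jensen's inequality gives $J\ge n/(2N)\ge1/4$. So $h\ge c_0\sqrt J$ in this range, for an absolute constant $c_0\in(0,1)$. For $4d/c_0\le\eta\le N$ it follows that
$$-\eta J'(\eta)\ge\frac{\E\cN}{2\eta}=\frac12\Big(h-\frac d\eta\Big)\ge\frac{c_0}4\sqrt J .$$
Integrating, $\sqrt{J(4d/c_0)}\ge c\ell$. As $J$ decreases, $h(\eta)\ge c'\ell$ for all $\eta\le d$.

Take $\eta=3d/(c'\ell)$, so that $\E\cN\ge2d$. Let $L\ge1$. If $\sigma_n>L\eta$, then $\cN\le2L^{-2}\cN_W(L\eta)$. Since $\alpha\ge\sqrt N$, Theorem \ref{thm:count} gives $\E\cN_W(L\eta)\le\E\cN_A(L\eta/\sqrt N)\le CLd$. For a large absolute constant $L$ we thus have $\E[\cN\one_{\{\sigma_n\le L\eta\}}]\ge\E\cN/2$. By Cauchy--Schwarz and \eqref{eq:second}, $\bp(\sigma_n\le L\eta)\ge c$. On this event $\sigma_n(A)\le L\eta/\sqrt N=Cs$.
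\end{proof}

\end{document}
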